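\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pd}{\check{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{notterm}[thm]{Notation and Terminology}
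\numberwithin{equation}{section}

\begin{document}

\title[Syzygies of the secant variety]{A sharp bound for the syzygies of the first secant variety in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a smooth projective variety be embedded by the $d$-th power of a very ample line bundle. We show that for all large $d$ its first secant variety is projectively normal and satisfies $N_{3,3d-5}$. The bound is optimal for projective spaces of dimension at least two. This proves Vermeire's conjecture on secant varieties of Veronese varieties in every dimension, once the degree is large.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is algebraically closed of characteristic zero. The first secant variety $\Sigma$ of a nondegenerate variety $X$ lies on no quadric. The simplest way for its resolution to begin is therefore with cubic generators and $p-1$ steps of linear syzygies, which is property $N_{3,p}$. For curves, sharp results on this property are due to Vermeire \cite{Vcurves} and to Ein, Niu and Park \cite{ENP}.

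In higher dimension, the main theorem of \cite{V} states that, under a positivity hypothesis, $N_{p+2\dim X}$ for $X$ implies $N_{3,p}$ for $\Sigma$. For the Veronese variety $v_d(\P^m)$ it is used there to obtain $N_{3,d-2m}$, and $N_{3,3d-7}$ when $m=2$. Ottaviani and Paoletti \cite{OP} conjectured that $v_d(\P^m)$ satisfies $N_{3d-3}$ (see \cite{Vu} for recent progress), and even this would only give $N_{3,3d-3-2m}$. Vermeire conjectured that the dimension plays no role, and that $N_{3,3d-5}$ holds for $m\geq2$ and $d\geq3$.

Since then, Ullery \cite{U} and Chou and Song \cite{CS} have studied the singularities of $\Sigma$. Choi, Lacini, Park and Sheridan \cite{CLPS} proved projective normality and $N_{3,p}$ for embeddings that are sufficiently positive relative to $p$. Choi and Park \cite{CP} gave effective bounds for $p\leq1$. Lacini \cite{L} proved $N_{3,p}$ for the embedding of an $m$-fold by $\omega_X(d)$ twisted by a nef line bundle, when $d\geq 2(2m+p)(m+1)+m^2$. Here $p$ grows like $d/(2m+2)$. We obtain the optimal growth together with the optimal constant.

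\begin{thm}\label{main}
Let $X\subset\P^n$ be a smooth projective variety of positive dimension. There is an integer $d_0$ such that, for all $d\geq d_0$, the secant variety $\Sigma$ of $X\subset\P H^0(\OO_X(d))$ is projectively normal and satisfies $N_{3,3d-5}$.
\end{thm}

For $X=\P^m$ with $m\geq2$, property $N_{3,3d-4}$ fails (Example~\ref{sharp}). The integer $d_0$ depends on $X\subset\P^n$ and our proof does not make it explicit, so we do not settle Vermeire's conjecture in small degrees.

As in \cite{V}, \cite{ENP} and \cite{CLPS}, the problem becomes one of vanishing for exterior powers of a syzygy bundle on $\Hilb^2$. We filter these powers by the number of factors divisible by a variable linear form, in the manner of the Grauert--M\"ulich theorem. A nonlinear syzygy in degree $d$ then descends to one in degree $d-1$, at least three steps earlier in the resolution. If the theorem failed, the loss would eventually be exactly three at each stage. Differentiating with respect to the linear form, a device familiar from work on general hyperplane sections such as \cite{HU}, shows that the descent maps satisfy Pl\"ucker relations. These force a long composite of them to vanish, which is a contradiction (Proposition~\ref{exact}). We run the argument twice: on $\P^n$, where it supplies the Ottaviani--Paoletti bound in large degree as an input, and then on $\Hilb^2\P^n$ (Theorem~\ref{hilb}). No result of \cite{V} or \cite{CLPS} is assumed.

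\begin{notterm}\label{maps}
Let $P=\P(U)=\P^n$, with $U=H^0(\OO(1))$. Enlarging the ambient space, we take $n\geq3$. We use the following objects.
\begin{itemize}
\item $\beta:Z\to P\times P$ is the blow-up of the diagonal, $E$ is its exceptional divisor, and $\OO(a,b)=\beta^*(\OO(a)\boxtimes\OO(b))$.
\item $\rho:Z\to Y=\Hilb^2P$ is the double cover. We have $\rho_*\OO_Z=\OO\oplus\OO(-\delta)$ with $\rho^*\delta=E$, and $T$ is the line bundle with $\rho^*T=\OO(1,1)$.
\item $\E_e=\rho_*\OO(e,0)$ and $A_e=T^e(-2\delta)=\ker(S^2\E_e\to\E_{2e})$.
\item $M_e=\ker(S^eU\otimes\OO_P\to\OO(e))$ and $F_e=\ker(S^eU\otimes\OO_Y\to\E_e)$.
\item On $Z$ we write $F_e$ for $\rho^*F_e$, and $M_e'$, $M_e''$ for the pullbacks of $M_e$ from the first and second factors.
\end{itemize}
On $Z$ there are exact sequences
\begin{equation}\label{basic}
0\to\wedge^aF_e\to\wedge^aM'_e\to\wedge^{a-1}F_e(0,e)(-E)\to0,
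\end{equation}
and likewise with the factors interchanged. For a graded module over a polynomial ring, $K_{p,q}$ is the part of degree $p+q$ of its $\Tor_p$ against the ground field. Thus $N_{3,p}$ for $\Sigma$ means that $K_{i,q}$ of its coordinate ring vanishes for $i\leq p$ and $q\geq3$. The \emph{fiber} of a morphism of complexes is its cone shifted by $[-1]$. Functors applied to complexes are derived.
\end{notterm}

\begin{notation}\label{conv}
Let $\Pd$ be the space of hyperplanes, with tautological sequence
$$0\to\OO(-1)\xrightarrow{\ y\ }U\otimes\OO\to Q\to0 .$$
Every construction involving the hyperplane $H=\P(Q)=\{y=0\}$ is made in families over $\Pd$. We write $Y_H$, $Z_H$, $M_{H,e}$, $F_{H,e}$ for the objects above formed for $H$. The derived direct image to $\Pd$ is denoted by $\Gamma$, and the twist by $\OO_{\Pd}(t)$ by $\langle t\rangle$.

All statements are for $d\gg0$. Unless otherwise specified, $e\in\{d-2,d-1,d\}$, the integers $b,b'\geq0$ are fixed, and the exponents of the exterior powers in any one bundle add up to at most $3d+\kappa$, where $\kappa$ is an arbitrary fixed constant.
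\end{notation}

\section{Boundedness}

We need a weak form of vanishing, which ignores very positive bundles on $\Pd$.

\begin{defn}
Consider a family of complexes $\G$ on varieties over $\Pd$, indexed by $d$ and possibly by other parameters. It is \emph{$w$-bounded} if for each constant $C$ there is a $d_1$ such that every member with $d\geq d_1$ satisfies
$$\Hom(\Gamma(\G),\OO(t)[-q])=0\qquad\text{for all }q>w\text{ and }t\leq Cd.$$
\end{defn}

This property passes to direct summands, to twists $\langle t\rangle$ with $|t|=O(d)$, and to filtered complexes whose graded pieces form a $w$-bounded family. We therefore usually omit such twists. Tensoring with a complex of vector spaces having cohomology in degrees $\leq w'$ raises $w$ by $w'$. If $\Gamma(\G)$ has cohomology only in degrees $\leq w$, then $\G$ is $w$-bounded. The converse holds for $d\gg0$ when $\G$ does not depend on the hyperplane.

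Bott's theorem \cite[Chapter 4]{W} gives, for a partition $\mu$,
\begin{equation}\label{bott}
\begin{aligned}
\Hom(S_\mu Q,\OO(t))&=0&&\text{if }\mu_1>t,\\
\Ext^1(S_\mu Q,\OO(t))&=0&&\text{if }\mu_2>t+1.
\end{aligned}
\end{equation}
The second part of the next lemma is a variant of Park's asymptotic vanishing theorem \cite{P}.

\begin{lemma}\label{one}
On $\P^m$, $m\leq n$, let $G=M_{e_1}\otimes\cdots\otimes M_{e_J}$, with $J\leq4d$ and arbitrary $e_a\geq d/3$. Then $H^i(G(c))=0$ in each of the following cases:
\begin{enumerate}
\item $i\geq1$ and $c\geq J-1$;
\item $i\geq2$ and $c\geq12n$;
\item $i\geq3$ and $c\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $M_{e_a}$ is $1$-regular, so $G$ is $J$-regular. This gives (1).

For (2) we use induction on $m$, the case $m=1$ being trivial, and descending induction on $c$. On the dual space of $\P^m$, the sheaf $H^i(G(c))\otimes\OO(-1)$ is then a quotient of $\mathcal H^{i-1}\Gamma(G(c+1)|_H)$. Because of the sequences
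\begin{equation}\label{restrict}
0\to S^{e_a-1}U\otimes\OO\langle-1\rangle\to M_{e_a}|_H\to M_{H,e_a}\to0,
\end{equation}
$G|_H$ is filtered by sums of bundles $G_j\langle j-J\rangle$, where $G_j$ is a product of $j$ of the $M_{H,e_a}$. The induction on $m$ settles $i\geq3$. If $\mathcal H^1\Gamma(G_j(c+1))\neq0$, then $j>12n$ by (1). This sheaf is a polynomial functor of $Q$ of degree at least $jd/3>mJ$, so each of its summands $S_\mu Q$ has $\mu_1>J$. By \eqref{bott}, $\mathcal H^1\Gamma(G(c+1)|_H)$ has no nonzero map to $\OO(-1)$. This settles $i=2$.

Part (3) follows from (2) by induction on $J$, using the sequence defining $M_{e_J}$.
\end{proof}

On a fiber of $E\to\Delta$, the bundle $\wedge^iF_1$ is the $1$-regular bundle $\Omega^i(i)$, and $\OO(-E)$ is $\OO(1)$. The theorem on formal functions gives, for $l\geq1$,
\begin{equation}\label{formal}
\begin{aligned}
R^l\beta_*(\wedge^iF_1(-uE))&=0&&\text{if }u\geq1-l,\\
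R^l\beta_*(\wedge^{i}F_1\otimes\wedge^{i'}F_1(-uE))&=0&&\text{if }u\geq1.
\end{aligned}
\end{equation}
This good behavior of exterior powers along $E$ is also used in \cite{CLPS} and \cite{L}.

\begin{lemma}\label{two}
Fix a coherent sheaf $\B$ on $Z$ and let
$$G=\wedge^{a_1}F_{e_1}\otimes\wedge^{a_2}F_{e_2}\otimes\wedge^{a_3}M'_{e_3}\otimes\wedge^{a_4}M''_{e_4}\otimes\B(c,c'),\qquad J=\textstyle\sum a_l.$$
Assume $R^{>0}\beta_*(\wedge^{i_1}F_1\otimes\wedge^{i_2}F_1\otimes\B)=0$ for $i_1\leq a_1$ and $i_2\leq a_2$. There is a constant $c_0\geq1$ such that, for $c,c'\geq c_0$,
$$H^i(Z,G)=0\qquad\text{for }i>w(c)+w(c'),$$
where $w(c)=0$ if $c\geq J+c_0$ and $w(c)=1$ otherwise. In the special case
\begin{equation}\label{special}
a_2=a_3=0,\qquad \B=\OO(-E),\qquad c\geq a_1,
\end{equation}
we may drop the assumption $c\geq c_0$ and take $w(c)=0$. The same holds on $Z_H$.
\end{lemma}

\begin{proof}
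Say that a complex is \emph{built from} others if it is obtained from them by extensions, direct summands and shifts $[l]$ with $l\geq0$. Vanishing of cohomology above a given degree is inherited.

Let $\M_e=R\beta_*F_e$. By \eqref{basic} it is the fiber of $M_e\boxtimes\OO\to\I_\Delta(0,e)$. Hence it is the direct image, from $P^4$ to the first two factors, of
$$\I_{\Delta_{13}}\otimes\I_{\Delta_{24}}\otimes\OO_{\Delta_{34}}(0,0,\lfloor e/2\rfloor,\lceil e/2\rceil).$$
A fixed finite resolution of $\OO_{\Delta_{34}}$ by sums of line bundles shows that $\M_e$ is built from bundles $M_{f}\boxtimes M_{f'}$ with $f,f'\geq d/3$.

The Koszul complex of $M_1'\to\OO(0,1)(-E)$ resolves $\wedge^iF_1$ on the left by the bundles $\wedge^lM_1'(0,i-l)((l-i)E)$, $l>i$. Also $R\beta_*\OO(hE)=\OO$ for $0\leq h<\dim P$. It follows that
\begin{equation}\label{kos}
\M_1\text{ and }R\beta_*(\wedge^iF_1(-E))\text{ are built from bundles }\wedge^lM_1\boxtimes\OO(-u),\ u\leq n.
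\end{equation}

By \eqref{basic}, the cone of $\beta^*\M_e\to F_e$ is the cone of $\beta^*\M_1\to F_1$ twisted by $\OO(0,e-1)$. So $F_e$ is an iterated extension of $\beta^*\M_e$, $F_1(0,e-1)$ and $\beta^*\M_1(0,e-1)[1]$. In characteristic zero, $\wedge^aF_e$ is then built from the complexes
$$\beta^*\bigl(\M_e^{\otimes(a-i-r)}\otimes\M_1^{\otimes r}\bigr)\otimes\wedge^iF_1\bigl(0,(e-1)(i+r)\bigr)[r].$$
Substitute this for the first two factors of $G$ and apply $R\beta_*$. A term with total shift $r>2n$ has no cohomology in nonnegative degrees. In the other terms only finitely many complexes
$$\M_1^{\otimes r}\otimes R\beta_*(\wedge^{i_1}F_1\otimes\wedge^{i_2}F_1\otimes\B)$$
occur. They lie in degrees $\leq0$, so they are built from finitely many line bundles. These terms are therefore built from bundles $G'(c-u)\boxtimes G''(c'-u')$, where $G'$ and $G''$ are as in Lemma~\ref{one} with at most $J$ factors, and $u,u'$ are bounded above. The K\"unneth formula gives the first claim.

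In case \eqref{special}, use \eqref{kos} in the last step. The bundle on the first factor is then $\OO(c)$ tensored with at most $a_1+1$ bundles that are $1$-regular, so it has no higher cohomology.
\end{proof}

\begin{prop}\label{local}
The following bundles are $0$-bounded. Each $M$ or $F$ may be either the bundle formed for $H$ or the restriction of the one formed for $P$.
\begin{enumerate}
\item On $H$, a product of at most three bundles $\wedge^{a_l}M_{e_l}$, twisted by $\OO(c)$ with $c\geq d/2$.
\item On $Z_H$, the bundle $G$ of Lemma~\ref{two}, with $\B=\OO(-E)$ or $\OO(-2E)$ and with $c,c'\geq d/2$.
\item On $Z_H$, the bundle $G$ in case \eqref{special}, with $c'\geq d/2$; and the same with the two factors interchanged.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{restrict} and its analogue for $F$, we may assume that all bundles are formed for $H$. By Lemmas~\ref{one} and~\ref{two}, the cohomology sheaves $\mathcal H^i$ on $\Pd$ vanish for $i\geq3$. They vanish for all $i\geq1$ unless some exponent $a_l$ is at least $d/12$, which we now assume. It suffices to kill $\Hom$ and $\Ext^1$ from $\mathcal H^1$ and $\mathcal H^2$ to $\OO(t)$. By \eqref{bott}, we need only show that these sheaves are sums of bundles $S_\mu Q$ with $\mu_2/d\to\infty$ uniformly.

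Replace each exterior power by its right Koszul resolution, with terms $\wedge^{a-m}S^eQ\otimes\OO(me)$ or $\wedge^{a-m}S^eQ\otimes S^m\E_e$. Only terms of total degree at most $2$ contribute to $\mathcal H^1$ and $\mathcal H^2$. Apart from the factors $\wedge^{a-m}S^eQ$, such a term is a positive line bundle on $H$, or is filtered by line bundles $\OO(u,v)(-hE)$ with $u,v\geq0$, $u+v\geq d/2$ and $0\leq h\leq4$. Their cohomology is polynomial in $Q$, since in the second case its constituents occur in $S^uQ\otimes S^vQ$ or in $H^0(S^l\Omega_H(u+v))$ for some $l<h$. By the Littlewood--Richardson rule, each $\mu$ contains a partition $\nu$ with $S_\nu Q\subset\wedge^aS^eQ$ for some $a\geq d/12-2$.

The weight $\nu$ is the sum of the exponent vectors of $a$ distinct monomials. For fixed $R$, at most $\binom{R+n-1}{n-1}$ of them have degree $\leq R$ in the variables other than the first. Hence $(n-1)\nu_2\geq R\bigl(a-\binom{R+n-1}{n-1}\bigr)$. As $R$ is arbitrary, $\nu_2/d\to\infty$.
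\end{proof}

\section{Descent}

In this section $(W,K,w)$ stands for $(P,M,1)$ or $(Y,F,2)$. Multiplication by $y$ embeds $K_{d-1}\langle-1\rangle$ as a subbundle $yK_{d-1}$ of $K_d$ on $\Pd\times W$. Let $\Phi_j\subset\wedge^NK_d$ be the image of $\wedge^jK_d\otimes\wedge^{N-j}(yK_{d-1})$. Reducing forms modulo $y$ gives maps
$$\Phi_j\to\Phi_j/\Phi_{j-1}\to G_j:=\wedge^jS^dQ\otimes\wedge^{N-j}K_{d-1}\langle j-N\rangle .$$
Let $\Psi_j$ be the fiber of the second map, and $\Omega_j$ the fiber of the composite. There are exact triangles
\begin{equation}\label{tri}
\Phi_{j-1}\to\Omega_j\to\Psi_j,\qquad\qquad\Omega_j\to\Phi_j\to G_j .
\end{equation}

Given $\mathcal F_0\to\mathcal F$, we say that $\mathcal F_0$ is \emph{$v$-invisible} in $\mathcal F$ if, for each $C$ and for $d\gg0$, every morphism $\Gamma(\mathcal F)\to\OO(t)[-q]$ with $q>v$ and $t\leq Cd$ vanishes on $\Gamma(\mathcal F_0)$. If in addition the cone is $v$-bounded, then so is $\mathcal F$.

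\begin{lemma}\label{invisible}
Let $\mathcal F_0\to\mathcal F$ be a morphism of complexes of vector bundles, and let $D$ be an effective Cartier divisor. Suppose that $\mathcal F_0(D)$ is $v$-bounded and that $\mathcal F_0(D)|_D\to\mathcal F(D)|_D$ factors through a $(v-1)$-bounded complex. Then $\mathcal F_0$ is $v$-invisible in $\mathcal F$.
\end{lemma}

\begin{proof}
Use the triangle $\mathcal F_0(D)|_D[-1]\to\mathcal F_0\to\mathcal F_0(D)$. By naturality, the map from its first term to $\mathcal F$ factors through a $v$-bounded complex. So the restriction to $\Gamma(\mathcal F_0)$ of a morphism as above factors through $\Gamma(\mathcal F_0(D))$, and is zero.
\end{proof}

\begin{prop}\label{soft}
Let $\T$ be a fixed vector bundle on $W$. Suppose that, for $N\leq3d+\kappa$, the bundle $\Phi_3\otimes\T$ is $w$-invisible in $\wedge^NK_d\otimes\T$, and that the $\Psi_j\otimes\T$ with $j\geq4$ are $w$-bounded. Then $H^{>w}(W,\wedge^NK_d\otimes\T)=0$ for $N\leq3d+\kappa$.
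\end{prop}

\begin{proof}
Let $d\geq d_1\gg0$ and $q>w$. A nonzero functional on $H^q$ gives a nonzero morphism $\Gamma(\wedge^NK_d\otimes\T)\to\OO[-q]$. By hypothesis, some $\Gamma(G_j\otimes\T)$ with $j\geq4$ then has a nonzero morphism to $\OO[-q]$. Hence $H^{>w}(\wedge^{N-j}K_{d-1}\otimes\T)\neq0$. Iterating gives $N\geq4(d-d_1)$, which is impossible for large $d$.
\end{proof}

If only $\Phi_2$ is invisible, this argument determines the bound only up to a constant. To remove the constant we use the following algebraic fact. In it, $Q$ is a vector space of dimension $n$ and $\Lambda_f=\wedge^3S^fQ$.

\begin{lemma}\label{plucker}
There is an $s$, depending only on $n$, such that for $d\gg0$ the space $\Lambda_d\otimes\Lambda_{d-1}\otimes\cdots\otimes\Lambda_{d-s}$ is spanned by tensors of two kinds:
\begin{enumerate}
\item those whose first factor lies in a summand $S_\mu Q$ with $\mu_1\geq3d-3$;
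\item those which have, in two adjacent places, an expression
$$\sum_{a=0}^3(-1)^a\,(v_1\wedge v_2\wedge ug_a)\otimes(g_0\wedge\cdots\widehat{g_a}\cdots\wedge g_3),\qquad u\in Q.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\dim\Lambda_2$, $r=3n-2$ and $s=rh$. Let $S=\Sym^3H$, with $\OO_S(1)$ descended from $\OO(1,1,1)$, and let $\J$ be the sheaf on $S$ of alternating functions on $H^3$. Then $\Lambda_f=H^0(S,\J(f))$. Put $m=\sum_{i=0}^s(d-i)$. Restriction to the small diagonal of $S^{s+1}$ gives
$$\pi:\Lambda_d\otimes\cdots\otimes\Lambda_{d-s}\to H^0(S,\J^{\otimes(s+1)}(m)).$$

\emph{Step 1: the tensors (2) span a space containing $\ker\pi$.} They span the image on global sections of the $d$-th twist of a fixed map of coherent sheaves on $\Sym^{3s+3}H$. By Serre vanishing the claim is local. Let $B$ be the coordinate ring of the complement of a hyperplane in $H$. We must show that the ideal of the small diagonal annihilates $(\wedge^3B)^{\otimes(s+1)}$ modulo the relations
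\begin{equation}\tag{$R_u$}
[v_1,v_2,uv_3]\;p\equiv\sum_{a=1}^3[v_1,v_2,ug_a]\;p(g_a\to v_3),\qquad p=[g_1,g_2,g_3].
\end{equation}
These are imposed in adjacent places, for $u\in B$ of degree at most one. Brackets denote wedge products and arrows denote substitution.

The quotient of $\wedge^3B\otimes\wedge^3B$ by $(R_1)$ is the Schur module $S_{(2,2,2)}B$, on which the swap acts trivially. So the factors commute, and $(R_u)$ holds in any two places. If $(R_u)$ and $(R_{u'})$ hold, then so does $(R_{uu'})$. Indeed, with a third factor $p'=[g_1',g_2',g_3']$ we have
\begin{align*}
[v_1,v_2,uu'v_3]\,p\,p'&\equiv\sum_a[v_1,v_2,ug_a]\,p(g_a\to u'v_3)\,p'\\
&\equiv\sum_{a,c}[v_1,v_2,ug_a]\,p(g_a\to u'g'_c)\,p'(g'_c\to v_3)\\
&\equiv\sum_c[v_1,v_2,uu'g'_c]\,p\,p'(g'_c\to v_3).
\end{align*}
Thus $(R_u)$ holds for all $u\in B$. The power sum $\tr u=u(x_1)+u(x_2)+u(x_3)$ acts on $\wedge^3B$ as a derivation. For $v=[v_1,v_2,v_3]$, the relations $(R_u)$ and $(R_1)$ give in turn
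$$(\tr u\cdot v)\,p\equiv\sum_{a,c}v(v_c\to ug_a)\,p(g_a\to v_c)\equiv v\,(\tr u\cdot p).$$
Power sums generate the symmetric functions, so their differences generate the ideal of the small diagonal. This proves Step 1.

\emph{Step 2: the images of the tensors (1) span the target of $\pi$.} For a linear form $\ell$, each $\ell(x_a)$ satisfies a monic cubic with symmetric coefficients. Since cubes of linear forms span all cubics, $B^{\otimes3}$ is generated over the symmetric functions by elements of degree at most $2$ in each point. Hence $\Lambda_2$ generates $\J(2)$.

Now $\Lambda_2=S_{(4,1,1)}Q\oplus S_{(3,3)}Q$ is spanned by elements $z^2\wedge zx\wedge zx'$ and $z^2\wedge zx\wedge x^2$. Choose $r$ general bases $\{t_{\alpha l}\}_{l=1}^h$ of such elements, and let $z_{\alpha l}$ be the corresponding forms $z$. Write $\nu_{\alpha l}=z_{\alpha l}^{\otimes3}\in H^0(\OO_S(1))$. The element $\tau_{\alpha l}=\nu_{\alpha l}^{d-2}t_{\alpha l}\in\Lambda_d$ has weight at least $3d-3$ in $z_{\alpha l}$, so it lies in the sum of the summands in (1).

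The $r$ sections $f_\alpha=\prod_l\nu_{\alpha l}$ have no common zero, because three points of $H$ lie on at most $3(n-1)$ of our general hyperplanes. Put $m'=m-h(d-2)$. We have $m-rh(d-2)\to\infty$. So Serre vanishing, applied to the Koszul complex of the $f_\alpha^{d-2}$ and to the surjection $\Lambda_2\otimes\OO\to\J(2)$, gives
\begin{align*}
H^0(\J^{\otimes(s+1)}(m))&=\sum_\alpha f_\alpha^{d-2}H^0(\J^{\otimes(s+1)}(m'))\\
&=\sum_{\alpha,l}f_\alpha^{d-2}t_{\alpha l}\,H^0(\J^{\otimes s}(m'-2))\subset\sum_{\alpha,l}\tau_{\alpha l}\,H^0(\J^{\otimes s}(m-d)).
\end{align*}
Finally, $\Lambda_{d-1}\otimes\cdots\otimes\Lambda_{d-s}$ maps onto $H^0(\J^{\otimes s}(m-d))$, again by Serre vanishing.
\end{proof}

\begin{prop}\label{exact}
Assume the following.
\begin{enumerate}
\item[(a)] For $N\leq3d-w$, the bundle $\Phi_2$ is $w$-invisible in $\wedge^NK_d$, and the $\Psi_j$ with $j\geq3$ are $w$-bounded.
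\item[(b)] For $N\leq3d$, the complexes $\Omega_2$, $\Omega_3$ and $\Psi_4$ are $(w+1)$-bounded.
\item[(c)] $H^{>w+1}(W,\wedge^NK_d)=0$ for $N\leq3d+1-w$.
\end{enumerate}
Then $H^{w+1}(W,\wedge^NK_d)=0$ for $N\leq3d-w$.
\end{prop}

\begin{proof}
Put $q=w+1$ and suppose that the conclusion fails for infinitely many $d$. For such $d$, let $N_d\leq3d-w$ be the least exponent for which it fails. By (a) and (c), the argument of Proposition~\ref{soft} shows for large $d$ that it also fails for $d-1$, with $N_{d-1}\leq N_d-3$. So $3d-N_d$ is defined and nonincreasing for large $d$. It is positive, hence eventually constant, and then $N_{d-1}=N_d-3$. Write $N=N_d$ and $\HH_d=H^q(\wedge^{N}K_d)\neq0$. By (c) there is a canonical morphism
$$\chi_d:\Gamma(\wedge^NK_d)\to\HH_d\otimes\OO[-q].$$

\emph{The descent maps.} By (a), $\chi_d$ vanishes on $\Gamma(\Phi_2)$, and its restriction to $\Gamma(\Phi_3)$ factors through $\Gamma(G_3)$. The latter lies in degrees $\leq q$, so such a factorization is given by a map of bundles
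$$\theta_d:\wedge^3S^dQ\otimes\HH_{d-1}\langle3-N\rangle\to\HH_d\otimes\OO .$$
By (a) and the minimality of $N_{d-1}$, the quotient $\wedge^NK_d/\Phi_3$ is $w$-bounded. Hence, for fixed $C$ and large $d$:
\begin{enumerate}
\item[(i)] If $\gamma:\HH_d\otimes\OO\to\OO(t)$ is nonzero and $t\leq Cd$, then $\gamma\theta_d\neq0$.
\end{enumerate}
Since $N-3\leq3d-4$, we get from \eqref{bott}:
\begin{enumerate}
\item[(ii)] $\theta_d$ vanishes on each $S_\mu Q\subset\wedge^3S^dQ$ with $\mu_1\geq3d-3$.
\end{enumerate}
We claim that moreover, at each point of $\Pd$ and for all $u\in Q$, $v_i\in S^dQ$ and $g_a\in S^{d-1}Q$:
\begin{enumerate}
\item[(iii)] $\sum_a(-1)^a\,\theta_d(v_1\wedge v_2\wedge ug_a)\,\theta_{d-1}(g_0\wedge\cdots\widehat{g_a}\cdots\wedge g_3)=0$.
\end{enumerate}

\emph{Proof of (iii).} Fix $\xi\in\mathfrak{gl}(U)$ and let $u$ be the image of $\xi y$ in $Q$. Pull $\Phi_2$ back along the automorphism $1+\epsilon\xi$ of $\Pd$ over the dual numbers. The result is the subsheaf $\mathcal P\subset(\wedge^NK_d)[\epsilon]$ generated by the elements
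$$v_1\wedge v_2\wedge(y+\epsilon\xi y)g_1\wedge\cdots\wedge(y+\epsilon\xi y)g_{N-2},\qquad v_i\in K_d,\ g_a\in K_{d-1}.$$
On $\Pd\times W$ it is an extension of $\Phi_2$ by $\epsilon\Phi_2$, and the coefficient of $\epsilon$ defines a map $\mathcal P\to\Phi_3$. The morphism $\chi_d$ is pulled back from a point and vanishes on $\Gamma(\Phi_2)$, so it also vanishes on $\Gamma(\mathcal P)$.

The composite $\mathcal P\to\Phi_3\to G_3$ equals $\mathcal P\to\Phi_2\to G_2\xrightarrow{\sigma}G_3$, where
$$\sigma(v_1\wedge v_2\otimes g_1\wedge\cdots\wedge g_{N-2})=\sum_a(-1)^{a-1}(v_1\wedge v_2\wedge ug_a)\otimes(g_1\wedge\cdots\widehat{g_a}\cdots\wedge g_{N-2}).$$
The fiber of $\mathcal P\to G_2$ is an extension of $\Omega_2$ by $\Phi_2$, which is $q$-bounded by (b), (c) and \eqref{tri}. Therefore $\theta_d\sigma:\Gamma(G_2)\to\HH_d\otimes\OO[-q]$ is zero.

Now fix $v_1,v_2\in S^dU$, and consider the filtrations in degree $d-1$. The map $\sigma$ is induced by the comultiplication
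$$\wedge^{N-2}K_{d-1}\to S^{d-1}Q\otimes\wedge^{N-3}K_{d-1}.$$
This sends $\Phi_4$ into $S^{d-1}Q\otimes\Phi_3$, compatibly with the comultiplication $G_4\to S^{d-1}Q\otimes G_3$. By the definition of $\theta_{d-1}$, the left side of (iii), viewed as a morphism out of $\Gamma(G_4)$, therefore vanishes on $\Gamma(\Phi_4)$. The fiber $\Omega_4$ is an iterated extension of $\Omega_3$, $G_3$ and $\Psi_4$. It is $q$-bounded by (b) and (c), since $N-5\leq3(d-2)+1-w$. So this morphism is zero. As $\xi$ is arbitrary, (iii) follows.

\emph{Conclusion.} By (ii), (iii) and Lemma~\ref{plucker}, the composite $\theta_d(p_0)\cdots\theta_{d-s}(p_s)$ vanishes at every point of $\Pd$, for all $p_i\in\wedge^3S^{d-i}U$. On the other hand, start from a nonzero functional $\gamma$ on $\HH_d$ and apply (i) $s+1$ times, with $C=3(s+1)$. This produces $p_0,\dots,p_s$ with $\gamma\,\theta_d(p_0)\cdots\theta_{d-s}(p_s)\neq0$, a contradiction.
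\end{proof}

Our first application is to $W=P$.

\begin{prop}\label{veronese}
We have $H^{\geq2}(P,\wedge^NM_d(b))=0$ if $b\geq1$ and $N\leq3d+\kappa$, and also if $b=0$ and $N\leq3d-1$.
\end{prop}

\begin{proof}
The bundle $M_d/yM_{d-1}$ is the kernel of $S^dQ\otimes\OO\to\OO_H(d)$. Hence
$$\Psi_j(b)=\wedge^{N-j}M_{d-1}\otimes\wedge^{j-1}M_{H,d}(d+b)[-1],$$
which is $1$-bounded by Proposition~\ref{local}.

We use descending induction on $b$, for all $\kappa$ at once, starting from Lemma~\ref{one}(2). If the claim holds for $b+1$, then $\Phi_j(b+1)$ is $1$-bounded. Its restriction to $H$ maps into the $j$-th step of the filtration of $\wedge^NM_d(b+1)|_H$ given by \eqref{restrict}. This step is filtered by sums of $\wedge^iM_{H,d}(b+1)$ with $i\leq j$, so it is $0$-bounded if $j\leq b+2$. By Lemma~\ref{invisible}, $\Phi_j(b)$ is $1$-invisible for $j\leq b+2$.

For $b\geq1$ we conclude by Proposition~\ref{soft}. For $b=0$ we apply Proposition~\ref{exact}, whose hypotheses (b) and (c) follow from Lemma~\ref{one}(3) and \eqref{tri}.
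\end{proof}

\section{Vanishing on the Hilbert Scheme}

We now take $W=Y$. Let $\tD\subset Z$ be the preimage of $H\times P$. It is the blow-up of $H\times P$ along the diagonal of $H$, and it contains $Z_H$ as a divisor of class $\OO(0,1)(-E)$. Let $D\in|T|$ be the divisor defined by the norm of $y$.

\begin{lemma}\label{sequences}
There are exact sequences
\begin{gather}
0\to\OO_D\to\rho_*\OO_{\tD}\to\OO_{Y_H}(-\delta)\to0,\label{s1}\\
0\to\wedge^NF_d\to\wedge^NS^dU\otimes\OO\to\rho_*(\wedge^{N-1}M'_d(d,0))\to\wedge^{N-2}F_d\otimes A_d\to0.\label{s2}
\end{gather}
The map $\wedge^j(F_d/yF_{d-1})\to\wedge^jS^dQ\otimes\OO$ is injective, and its cokernel is the kernel of a surjection
\begin{equation}\label{s3}
\rho_*\bigl(\wedge^{j-1}M'_{H,d}\otimes\OO_{\tD}(d,0)\bigr)\to\wedge^{j-2}F_{H,d}\otimes A_d .
\end{equation}
\end{lemma}

\begin{proof}
Locally $\rho_*\OO_Z=\OO\oplus\OO\eta$ with $\eta^2\in\OO$, and $y=y_0+y_1\eta$. The regular sequence $y_0,y_1$ defines $Y_H$, and $y_0^2-y_1^2\eta^2$ defines $D$. This gives \eqref{s1}.

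In \eqref{s2} the middle map is the Koszul differential, and the last comes from \eqref{basic} and the projection $\rho_*\OO\to\OO(-\delta)$. Locally write $S^dU\otimes\OO=F_d\oplus\E_d$. The middle map kills $\wedge^NF_d$ and is the identity on $\wedge^{N-1}F_d\otimes\E_d$. On the remaining summand it is $\wedge^{N-2}F_d\otimes\det\E_d$ tensored with $\OO\to\rho_*\OO$. This proves \eqref{s2}.

The bundle $F_d/yF_{d-1}$ is the kernel of $S^dQ\otimes\OO\to\E_d/y\E_{d-1}=\rho_*\OO_{\tD}(d,0)$. Away from $Y_H$ this is an elementary modification along $D\cong\tD$, and the last claim is clear. Near a point of $Y_H$ we can write $S^dQ\otimes\OO=F^\circ\oplus\E_d$, with $F_d/yF_{d-1}=F^\circ\oplus y\E_{d-1}$. The computation used for \eqref{s2} then reduces the claim to \eqref{s1}.
\end{proof}

Besides $\Phi_j$, we use two more filtrations of $\wedge^kF_e$, for $e\in\{d-1,d\}$. They are defined in the same way from larger subbundles:
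\begin{itemize}
\item $\Phi'_j$ on $\tD$, from the subbundle $yM''_{e-1}\subset F_e$;
\item $\Phi''_j$ on $Y_H$ or $Z_H$, from the subbundle $yS^{e-1}U\otimes\OO\subset F_e$, whose quotient is $F_{H,e}$.
\end{itemize}
We have $\Phi_j\subset\Phi'_j\subset\Phi''_j$ wherever these are defined.

\begin{lemma}\label{divisor}
On $\tD$, let $\G=\wedge^aM'_{H,d}(c,b)(-tE)$ with $t\in\{0,1\}$ and $c\geq1$.
\begin{enumerate}
\item Suppose that $c\geq d/2$, or that $a=t=0$ and $i\leq c+1$. Then $(\Phi'_i/\Phi'_{i-1})\otimes\G$ is $2$-bounded. It is $1$-bounded if $b\geq1$ or $k-i\leq3e-4$.
\item Suppose that $c\geq d/2$. Then $\wedge^kF_e\otimes\G$ is $2$-bounded. It is $1$-bounded if $b\geq1$, or if $b=t=0$ and $k\leq3e-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The quotient $F_e/yM''_{e-1}$ is the kernel of $M'_{H,e}\to\OO_{Z_H}(0,e)(-E)$. So the bundle in question is the kernel of a surjection
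$$\wedge^{k-i}M''_{e-1}\otimes\wedge^iM'_{H,e}\otimes\G\to\wedge^{k-i}M''_{e-1}\otimes\wedge^{i-1}F_{H,e}\otimes\G(0,e)(-E)|_{Z_H}.$$
The target is $0$-bounded by Proposition~\ref{local}(2) or (3). If $t=0$, then $\Gamma$ of the source is
$$\Gamma\bigl(\wedge^iM_{H,e}\otimes\wedge^aM_{H,d}(c)\bigr)\otimes R\Gamma(P,\wedge^{k-i}M_{e-1}(b)).$$
The first factor is $0$-bounded, by Proposition~\ref{local}(1) or Lemma~\ref{one}(1). The second lies in degrees $\leq2$ by Lemma~\ref{one}(3), and in degrees $\leq1$ in the stated cases by Proposition~\ref{veronese}. If $t=1$, the source is the kernel of the restriction to $E\cap\tD$ of the source for $t=0$. That restriction pushes down to the diagonal of $H$, where it is $0$-bounded by Proposition~\ref{local}(1).

(2) Only the case $b=t=0$, $k\leq3e-2$ needs more. Here the pieces with $i\geq2$ are $1$-bounded by (1). Apply Lemma~\ref{invisible} to $\Phi'_1\otimes\G$ and the divisor $Z_H$. The bundle $\Phi'_1\otimes\G(0,1)(-E)$ is $1$-bounded by (1). On $Z_H$ the inclusion factors through $\Phi''_1\otimes\G(0,1)(-E)$. This is filtered by sums of $\wedge^iF_{H,e}\otimes\wedge^aM'_{H,d}(c,1)(-E)$ with $i\leq1$, so it is $0$-bounded by Proposition~\ref{local}(3). Hence $\Phi'_1\otimes\G$ is $1$-invisible.
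\end{proof}

\begin{lemma}\label{psi}
The complexes $\Psi_j\otimes\rho_*\OO(b,b')$ are $3$-bounded, and are $2$-bounded if $b,b'\geq1$. The complexes $\Psi_j$ with $N-j\leq3d-5$ are $2$-bounded.
\end{lemma}

\begin{proof}
By Lemma~\ref{sequences}, $\Psi_j$ is $\wedge^{N-j}F_{d-1}$ tensored with the complex \eqref{s3}, placed in degrees $1$ and $2$. With or without the twist, the term in degree $2$ is $0$-bounded, by Proposition~\ref{local}(2) applied to its pullback to $Z_H$. To the term in degree $1$ we apply Lemma~\ref{divisor}(2) with $e=d-1$, noting that $\rho^*\rho_*\OO(b,b')$ is an extension of $\OO(b,b')$ by $\OO(b',b)(-E)$.
\end{proof}

For $N\leq3d-1$, the two middle terms of \eqref{s2} have no higher cohomology, by Proposition~\ref{veronese}. Thus
\begin{equation}\label{shift}
H^i(Y,\wedge^{N-2}F_d\otimes A_d)\cong H^{i+2}(Y,\wedge^NF_d)\qquad\text{for }i\geq1,\ N\leq3d-1.
\end{equation}

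\begin{prop}\label{higher}
The following groups vanish:
\begin{enumerate}
\item $H^{\geq2}(Z,\wedge^{N-2}F_d(c,d)(-E))$, for $c\geq d/2$ and $N\leq3d-1$;
\item $H^{\geq4}(Y,\wedge^NF_d)$, for $N\leq3d-1$;
\item $H^{\geq4}(Z,\wedge^NF_d(1,0))$, for $N\leq3d+\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be $\wedge^kF_d$ with $k\leq3d-2$, or $\wedge^kF_d(0,1)(-E)$ with $k\leq3d+\kappa$. We claim that $H^{\geq3}(Z,G(c,0))=0$ for $c\geq d/2$.

For $c\geq5d$, twist \eqref{basic} so that $G(c,0)$ is its left term. The middle term pushes down to $\wedge^kM_d(c)$ or $\wedge^kM_d\otimes M_1(c)$, and has no higher cohomology. The right term has $H^{\geq2}=0$ by Lemma~\ref{two}. For smaller $c$, use descending induction and the sequence
$$0\to G(c,0)\langle-1\rangle\to G(c+1,0)\to G(c+1,0)|_{\tD}\to0.$$
The last term is $1$-bounded by Lemma~\ref{divisor}(2), uniformly in $c$. This proves the claim.

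Part (1) follows from the claim, Lemma~\ref{one}(2), and \eqref{basic} with $a=N-1$. Part (2) follows from (1) and \eqref{shift}, as $A_d$ is a summand of $\rho_*(\OO(d,d)(-E))$. For (3), interchange the factors and use
$$0\to\wedge^NF_d(0,1)\to\wedge^NM''_d(0,1)\to\wedge^{N-1}F_d(d,1)(-E)\to0,$$
together with the claim and Lemma~\ref{one}(3).
\end{proof}

\begin{thm}\label{hilb}
For $d\gg0$ and $N\leq3d-2$ we have $H^3(Y,\wedge^NF_d)=0$.
\end{thm}

\begin{proof}
We verify the hypotheses of Proposition~\ref{exact}. Hypothesis (c) is Proposition~\ref{higher}(2).

\emph{Step 1: $H^{\geq3}(Z,\wedge^NF_d(b,b'))=0$ for $1\leq b,b'\leq c_0$ and $N\leq3d+\kappa$.} For $b=b'=c_0$ this is Lemma~\ref{two} with $\B=\OO$. We use descending induction on $b+b'$, for all $\kappa$ at once, and may assume $b<c_0$. By induction and Lemma~\ref{psi}, $\rho^*\Phi_3(b+1,b')$ is $2$-bounded. By Lemma~\ref{divisor}(1), $\Phi'_3(b+1,b')$ is $1$-bounded. Lemma~\ref{invisible} for the divisor $\tD$ shows that $\rho^*\Phi_3(b,b')$ is $2$-invisible. Now apply Proposition~\ref{soft} with $\T=\rho_*\OO(b,b')$.

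\emph{Step 2: hypothesis (a).} The statement about $\Psi_j$ is in Lemma~\ref{psi}. For $\Phi_2$ we apply Lemma~\ref{invisible} on $Y$, with the divisor $D$. Since $T$ is a summand of $\rho_*\OO(1,1)$, Step 1 and Lemma~\ref{psi} show that $\Phi_2\otimes T$ is $2$-bounded. By \eqref{s1}, the restriction to $D$ of $\Phi_2\otimes T\to\wedge^NF_d\otimes T$ factors through the complex
$$\rho_*\Phi'_2\otimes T\to\Phi''_2\otimes T(-\delta),$$
placed in degrees $0$ and $1$. Its first term is $1$-bounded by Lemma~\ref{divisor}(1). So it is enough to show that
$$H^{>0}(Y_H,\wedge^jF_{H,d}\otimes T(-\delta))=0\qquad\text{for }j\leq2.$$

The variety $Y_H$ is a $\P^2$-bundle over the Grassmannian of lines in $H$. Let $0\to\mathcal K\to Q\otimes\OO\to\mathcal R\to0$ be the tautological sequence there, with $\mathcal R$ of rank two, and let $\mathcal N=\ker(S^dQ\otimes\OO\to S^d\mathcal R)$. Then $T(-\delta)=\det\mathcal R$, and $F_{H,d}/\mathcal N=S^{d-2}\mathcal R\otimes A_1$, where $A_1$ has degree $-1$ on the fibers. For $j\leq2$ the derived direct image of our bundle is therefore $\wedge^j\mathcal N\otimes\det\mathcal R$. The Koszul complex resolves $\mathcal N$ on the left by sums of exterior powers of $\mathcal K$. We are reduced to the bundles $\det\mathcal R\otimes S_\nu\mathcal K$ with $\nu_1\leq2$. By Bott's theorem these have no higher cohomology: the weight $(1,1,\nu)$ is dominant if $\nu_1\leq1$, and all cohomology vanishes if $\nu_1=2$.

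\emph{Step 3: hypothesis (b).} We may work on $Z$. Every $\Psi_j$ is $3$-bounded by Lemma~\ref{psi}. By \eqref{tri} it remains to show that $\Phi_{j-1}$ is $3$-invisible in $\Omega_j=[\Phi_j\to G_j]$ for $j\leq3$. We apply Lemma~\ref{invisible} with the divisor $\tD$. The bundle $\Phi_{j-1}(1,0)$ is $3$-bounded, by Lemma~\ref{psi} and Proposition~\ref{higher}(3). Since $M''_{d-1}/F_{d-1}$ has rank one, we have $\Phi'_{j-1}\subset\Phi_j|_{\tD}$. This subbundle maps to zero in $G_j$, because $yM''_{d-1}$ maps to zero in $S^dQ$. So on $\tD$ the map $\Phi_{j-1}\to\Omega_j$ factors through $\Phi'_{j-1}$. Finally, $\Phi'_{j-1}(1,0)$ is $2$-bounded by Lemma~\ref{divisor}(1).
\end{proof}

\section{Syzygies}

Let $X\subset P$ be as in Theorem~\ref{main}. Put $Y_X=\Hilb^2X\subset Y$ and $Z_X=\rho^{-1}(Y_X)$. Both are smooth.

\begin{prop}\label{onX}
For $d\gg0$, $i\geq1$ and $0\leq p\leq3d-5$, we have
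$$H^i(Y_X,\wedge^{p+i}F_d\otimes A_d)=0.$$
\end{prop}

\begin{proof}
We may assume $i\leq2n$. Put $G=\wedge^{p+i}F_d\otimes A_d$. Choose $r$ forms of one degree $a$ that generate $\I_X$. They give a section of $\E_a^{\oplus r}$ with zero scheme $Y_X$, and so an exact sequence
$$0\to\B\to(\E_a^*)^{\oplus r}\to\OO_Y\to\OO_{Y_X}\to0.$$
It suffices to show that $H^i(Y,G)$, $H^{i+1}(Y,G\otimes\E_a^*)$ and $H^{i+2}(Y,G\otimes\B)$ vanish.

The first group vanishes for $i=1$ by \eqref{shift} and Theorem~\ref{hilb}, for $i=2$ by \eqref{shift} and Proposition~\ref{higher}(2), and for $i\geq3$ by Lemma~\ref{two}.

Duality for $\rho$ gives $G\otimes\E_a^*=\rho_*(\wedge^{p+i}F_d(d-a,d)(-E))$. So the second group vanishes for $i=1$ by Proposition~\ref{higher}(1), and for $i\geq2$ by Lemma~\ref{two}.

The third group vanishes by Lemma~\ref{two}, once we know that
$$R^{>0}\beta_*(\wedge^jF_1\otimes\rho^*\B(-2E))=0\qquad\text{for all }j.$$
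This is local near a point $(x,x)$ of the diagonal. Near $x$, trivialize $\OO(1)$ and change the basis of $\OO^{\oplus r}$, so that the generators of $\I_X$ become a regular sequence (or a unit) followed by zeros. The nonzero ones cut out $Y_X$ in the expected codimension, and $\rho^*\E_a^*\cong\OO\oplus\OO(E)$. The Koszul complex then resolves $\rho^*\B$ on the left, with $l$-th term a sum of bundles $\OO(hE)$ with $h\leq l+2$. After tensoring with $\wedge^jF_1(-2E)$, this term has $R^{>l}\beta_*=0$ by \eqref{formal}, as required.
\end{proof}

What remains is the standard passage from the Hilbert scheme to the secant variety; compare \cite[Remark 6.4]{CLPS}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L=\OO_X(d)$ and $\widetilde\Sigma=\P(\E_d|_{Y_X})$. The bundle $\OO(1)$ maps $\widetilde\Sigma$ onto $\Sigma$, and $Z_X\subset\widetilde\Sigma$ is a divisor of class $\OO(2)\otimes A_d^{-1}$. Let $R=\bigoplus_\ell H^0(Y_X,S^\ell\E_d)$ be the section ring of $\OO(1)$, which is normal. For $d\gg0$ there is an exact sequence of modules over $\Sym(S^dU)$,
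$$0\to J\to R\to\bigoplus_{\ell\geq0} H^0(X,L^\ell)\to0,\qquad J_\ell=H^0(Y_X,S^{\ell-2}\E_d\otimes A_d).$$

The classes $A_d-K_{Y_X}$ and $A_d-K_{Y_X}-\delta$ are ample for $d\gg0$. Indeed, they pull back to $(L\otimes\omega_X^{-1})^{\boxtimes2}(-hE)$ on $Z_X$, with $h=\dim X$ and $h=\dim X+1$. On $\widetilde\Sigma$ we have
$$\OO(\ell)+A_d=K_{\widetilde\Sigma}+Z_X+\OO(\ell)+(A_d-K_{Y_X}-\delta).$$
Kodaira vanishing, on $Y_X$ for $\ell=0$ and on $\widetilde\Sigma$ and $Z_X$ for $\ell\geq1$, gives $H^{>0}(Y_X,S^\ell\E_d\otimes A_d)=0$. Also $H^{>0}(X,L^\ell)=0$ for $\ell\geq1$. The Koszul resolutions of the exterior powers of $F_d$ and $M_d$ now give, for $q\geq3$,
\begin{align*}
K_{p,q}(J)&=H^{q-2}(Y_X,\wedge^{p+q-2}F_d\otimes A_d),\\
K_{p,q}\bigl(\textstyle\bigoplus H^0(L^\ell)\bigr)&=H^{q-1}(X,\wedge^{p+q-1}M_d\otimes L).
\end{align*}
Let $p\leq3d-5$. The first group vanishes by Proposition~\ref{onX}. The second vanishes by Lemma~\ref{one}(2), applied to a fixed resolution of $\OO_X$ by sums of line bundles. Hence $K_{p,q}(R)=0$ for $p\leq3d-5$ and $q\geq3$. The same holds over $\Sym H^0(L)$, since $S^dU\to H^0(L)$ is onto and the Koszul groups over the smaller ring are direct summands.

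Finally, $R_1=H^0(L)$ and $J_2=H^0(A_d)=\ker(S^2H^0(L)\to H^0(L^2))$. So $R_2$ and $S^2H^0(L)$ have the same dimension. The map $S^2H^0(L)\to R_2$ is injective because no quadric contains $\Sigma$, so it is bijective. As $K_{0,q}(R)=0$ for $q\geq3$, the ring $R$ is generated in degree one. It is therefore the homogeneous coordinate ring of $\Sigma$, and the theorem follows.
\end{proof}

As for the Veronese variety itself \cite{OP}, plane cubics show that one cannot do better.

\begin{ex}\label{sharp}
Let $X=\P^2$ and $d\gg0$, and form $Y$ and $F_d$ for $\P^2$ itself. For a smooth cubic $C$, consider the restriction map $F_d\to H^0(\OO_C(d))\otimes\OO_Y$, whose target has rank $3d$. It is generically surjective, because forms vanishing on $C$ separate two general points. It drops rank along the reduced divisor in $|T^3|$ of subschemes meeting $C$. This gives a nonzero map $\wedge^{3d}F_d\to T^{-3}=\omega_Y$, so $H^4(Y,\wedge^{3d}F_d)\neq0$.

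By \eqref{s2}, the group $K_{3d-4,4}(J)=H^2(Y,\wedge^{3d-2}F_d\otimes A_d)$ surjects onto this $H^4$. It injects into $K_{3d-4,4}(R)$, since $K_{3d-3,3}(\bigoplus H^0(L^\ell))=0$ by Lemma~\ref{one}(2). Thus $N_{3,3d-4}$ fails.

For $\P^m$ with $m\geq2$, the inclusion of a plane and a projection onto it make the Koszul complex for the plane a direct summand of the one for $\P^m$. We conclude that for $m\geq2$ and $d\gg0$, the secant variety of $v_d(\P^m)$ satisfies $N_{3,p}$ if and only if $p\leq3d-5$.
\end{ex}

\end{document}
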